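# Nearly Quadratic Lower Bounds for Near-Maximum Matchings in a Single Pass

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that finding a near-maximum matching in one pass requires nearly quadratic space, even when no edge is ever deleted. Specifically, for $\epsilon=2^{-(\log^* n)^{O(1)}}$, every randomized single-pass algorithm that finds a $(1-\epsilon)$-approximate matching in an insertion-only stream on $n$ vertices uses $n^{2-o(1)}$ bits. At this accuracy the known lower bounds were $n^{1+o(1)}$. It follows that space $f(\epsilon)\,n^{2-\delta}$ is impossible for any fixed $\delta>0$ unless $f$ has tower-type growth.

The bound comes from a new construction of Ruzsa–Szemerédi graphs. We build $n$-vertex graphs that decompose into $n^{1-o(1)}$ induced matchings, each of size $n/2^{(\log^* n)^{O(1)}}$. Earlier constructions with polynomially many induced matchings lose at least a power of $\log n$ in the size of each matching.

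## 1 Introduction

A streaming algorithm reads a large input once and keeps only a small summary of it. For graph problems, the first question is whether the summary can be polynomially smaller than the adjacency matrix. We study this question for maximum matching.

**Definition 1.** An *insertion-only stream* lists the edges of an $n$-vertex graph in an adversarial order. A *dynamic stream* may also delete edges. A matching is *$(1-\epsilon)$-approximate* if it has at least $(1-\epsilon)\,\mathsf{opt}$ edges, where $\mathsf{opt}$ is the maximum matching size of the final graph.

For dynamic streams the answer is known. Assadi, Khanna, Li and Yaroslavtsev [AKLY15] showed that linear sketches need $n^{2-o(1)}/\alpha^3$ bits to find a matching of size $\mathsf{opt}/\alpha$, and that $\tilde O(n^2/\alpha^3)$ bits suffice when $\alpha<\sqrt n$. Konrad [Kon15] independently obtained weaker bounds. Dark and Konrad [DK20] and Assadi and Shah [AS22] then determined the space for all algorithms. In particular, every constant approximation takes quadratic space.

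Much less is known without deletions. The greedy algorithm achieves ratio $1/2$ in $O(n\log n)$ bits, and an exact solution takes $\Omega(n^2)$ bits [FKMSZ05]. A sequence of lower bounds [GKK12, Kap13, Kap21, AJX26a] ended with the theorem of Assadi, Jiang and Xiang [AJX26b] that greedy is optimal in $n\,\mathrm{polylog}\,n$ space. The hard instances in this line of work have only $n^{1+o(1)}$ edges. In the other direction, Assadi, Behnezhad, Khanna and Li [ABKL23] achieve ratio $1-o(1)$ in $n^2/2^{\Theta(\log^* n)}$ bits. These results leave room for a $(1-\epsilon)$-approximation in, for example, $2^{2^{1/\epsilon}}n^{1.01}$ bits.

**Ruzsa–Szemerédi graphs.** The gap reflects an open problem in extremal graph theory. An $(r,t)$-RS graph is an edge-disjoint union of $t$ induced matchings of size $r$. Dense RS graphs with $r$ close to $n$ give streaming lower bounds [GKK12], and their absence gives streaming algorithms [ABKL23]. The table compares the main constructions.

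| Construction | Size $r$ | Number $t$ |
|---|---|---|
| Ruzsa and Szemerédi [RS78] | $n/2^{O(\sqrt{\log n})}$ | $\Omega(n)$ |
| Alon, Moitra and Sudakov [AMS12] | $n^{1-o(1)}$ | $(1-o(1))\binom n2/r$ |
| Fischer et al. [FLNRRS02] | $\Omega(n)$ | $n^{\Omega(1/\log\log n)}$ |
| Behrend's sphere argument [Beh46] in a wider box | $n/(\log n)^{O(1/\delta)}$ | $n^{1-\delta}$ |
| This paper | $n/2^{(\log^* n)^{O(1)}}$ | $n^{1-o(1)}$ |

### 1.1 Our results

Our main result is the construction in the last row. We have not tried to optimize the exponent of $\log^* n$.

**Theorem 1.** *For every sufficiently large $n$ there is a bipartite $(r,t)$-RS graph on $n$ vertices with*
$$r\ge n\big/2^{(\log^* n)^{41}}\qquad\text{and}\qquad t\ge n^{1-1/(2\log^* n)} .$$

The matchings are indexed by messages, and an edge records what happens when a message is added into an array of counters. As in [Beh46, FLNRRS02], inner products distinguish the correct message from the others. The known form of this test needs long counters, which is the source of the $\log\log n$ in the bound of Fischer et al. We let many parts of the message share the same counters, and we combine their tests along trees of depth $O(\log^* n)$.

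Several ingredients have precedents elsewhere:

- RS graphs were viewed as communication protocols in [LPS19, AlS20].
- Decoding shared counters in a fixed order resembles superposition coding [Cov72].
- Working in memory that already holds other data resembles catalytic computation [BCKLS14].
- Our counters are designed to have the output property in Burke's theorem on queues [Bur56, Kel79].

Combined with the reduction of [GKK12], Theorem 1 gives our streaming bound.

**Theorem 2.** *Let $n$ be sufficiently large and let $\epsilon\le 2^{-(\log^* n)^{42}}$. Any single-pass algorithm that finds a $(1-\epsilon)$-approximate matching with probability $2/3$ in insertion-only streams of $n$-vertex bipartite graphs uses at least $n^{2-1/\log^* n}$ bits.*

*Consequently, if $f(\epsilon)\,n^{2-\delta}$ bits suffice for some fixed $\delta>0$ and all $n$ and $\epsilon$, then $f(\epsilon)$ is at least a tower of twos of height $(\log (1/\epsilon))^{\Omega(1)}$.*

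The exponent $2$ is optimal, since an algorithm can store the graph. The theorem applies, for instance, to $\epsilon=1/\log\log\cdots\log n$ with any fixed number of logarithms.

The same graphs apply to the simultaneous model of [AKLY15]. For a constant approximation, the hard distribution there uses $n^{o(1)}$ players. We reduce this number to a function of $\log^* n$.

**Theorem 3.** *Fix $\alpha\ge1$. For every sufficiently large $n$ there is $k\le 2^{(\log^* n)^{42}}$ such that, in any $k$-player simultaneous protocol that finds a matching of size $\mathsf{opt}/\alpha$ with probability $2/3$, some player sends at least $n^{2-1/\log^* n}$ bits.*

We do not settle the case of constant $\epsilon$. Our matchings miss linear size by a factor that tends to infinity, although it grows more slowly than every iterated logarithm.

**Recent related work.** Yoshida [Yos26] obtains $n^{1-o(1)}$ matchings of linear size when inducedness is relaxed to a weaker condition called positivity. An ordered relaxation of RS graphs controls the update time of recent algorithms for fully dynamic matching [BG24, AKK25], and Pratt [Pra25] showed that it is roughly equivalent to the original notion. Every RS graph is an ordered RS graph, so Theorem 1 holds for that notion too.

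### 1.2 Organization

Section 2 collects the tools, including a lemma that turns a certain kind of test into an RS graph. Section 3 builds the test and proves Theorem 1. Section 4 derives Theorems 2 and 3, and Section 5 concludes. Three routine calculations appear in Appendix A.

## 2 Preliminaries

Logarithms are to base two. We write $\log^* n$ for the number of logarithms needed to bring $n$ down to at most $1$. Distances between distributions are total variation distances.

### 2.1 Codes

We use the following instance of the Gilbert–Varshamov bound (see Appendix A.1).

**Claim 2.1.** *Let $h$ be sufficiently large, let $q=2^{h-2}$, and let $g$ be a positive multiple of $h^2$. Put $b=(1+h^{-2})g$. There is a map $\mathrm{Enc}:\{0,\dots,q-1\}^g\to\{0,\dots,q-1\}^{b}$ under which distinct inputs have images differing in at least $b/h^4$ positions.*

### 2.2 Communication models

In the *one-way model*, Alice sends one message to Bob, who announces the answer. A single-pass algorithm with $s$ bits of memory gives a one-way protocol with an $s$-bit message: Alice runs it on her edges and sends its state.

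In the *simultaneous model*, each of $k$ players holds a set of edges and sends one message to a coordinator. The coordinator must output a matching in the union of these sets. As in [AKLY15], the sets may overlap. Both models allow public randomness.

### 2.3 Ruzsa–Szemerédi graphs

**Definition 2.** A matching $M$ in a graph is *induced* if every edge with both endpoints covered by $M$ belongs to $M$. A graph is an *$(r,t)$-RS graph* if its edges can be partitioned into $t$ induced matchings of size $r$.

We obtain RS graphs from the following object.

**Definition 3.** Let $J$ be a finite set of *messages* and let $Y$ be a set of size $N$. A *$K$-color test* consists of a random variable $x$, a map $y(x,j)\in Y$, colorings $\chi(x,j)$ and $\chi'(y,j)$, and a set of *good* pairs $(x,j)$. They must satisfy three conditions.

1. For every $j\in J$, the pair $(x,j)$ is good with probability at least $3/4$, and $y(x,j)$ is within distance $1/4$ of uniform.
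2. Over all good pairs, the color pair $\big(\chi(x,j),\chi'(y(x,j),j)\big)$ takes at most $K$ values.
3. If $(x,j)$ is good, $y=y(x,j)$, $\chi(x,i)=\chi(x,j)$ and $\chi'(y,i)=\chi'(y,j)$, then $i=j$.

The range of $x$ may be arbitrarily large, but its distribution does not depend on the message.

**Lemma 2.2.** *A $K$-color test yields a bipartite $(r,t)$-RS graph with $N$ vertices on each side, $r\ge N/(8K)$ and $t\ge |J|/(8K^2)$.*

**Proof.** Fix $j$. For a color pair $\kappa$, let $p_\kappa(y)$ be the probability that $(x,j)$ is good, has color pair $\kappa$, and satisfies $y(x,j)=y$. Condition 1 gives $\sum_y\min\{1/N,\sum_\kappa p_\kappa(y)\}\ge 1/2$. Hence some $\kappa$ satisfies
$$\sum_y\min\{1/N,\,p_\kappa(y)\}\ge \frac1{2K}.$$
Fix one $\kappa$ for which this holds for at least $|J|/K$ messages, and discard the other messages.

The right side of the graph is $Y$. The left side consists of $N$ independent samples of $x$. Say that $j$ *reaches* $y$ if, for some sample $x$, the pair $(x,j)$ is good, has color pair $\kappa$, and satisfies $y(x,j)=y$.

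The expected number of vertices reached by $j$ is at least $\sum_y(1-e^{-Np_\kappa(y)})\ge N/(4K)$. This number never exceeds $N$, so it is at least $r=\lceil N/(8K)\rceil$ with probability at least $1/(8K)$. Fix samples for which at least $|J|/(8K^2)$ messages reach $r$ vertices each.

For each such message $j$, choose $r$ reached vertices and join each to one sample witnessing that it is reached. These edges form a matching $M_j$, because $y(x,j)$ is a function of $x$. Suppose both ends of an edge of $M_j$ are covered by $M_i$. Then $i$ and $j$ have the same colors at both ends, and condition 3 gives $i=j$. Thus the matchings are disjoint and are induced in their union. ∎

## 3 RS graphs with $n^{1-o(1)}$ matchings of size $n/2^{(\log^* n)^{O(1)}}$

In this section we prove the following theorem, from which Theorem 1 follows by Lemma 2.2.

**Theorem 4.** *Let $n$ be sufficiently large, and let $h$ be a power of two with $100\log^* n\le h<200\log^* n$. There is a $2^{h^{40}}$-color test with $n/4\le N\le n/2$ and $|J|\ge n^{1-13/h}$.*

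We first describe the plan. The variable $x$ contains a random memory of about $\log n$ bits, and $y(x,j)$ is this memory after a process driven by $j$. The message is written on the leaves of several trees.

Each internal node receives random positions from its children and adds the symbols at those positions to its counters. Unless it is a root, it also subtracts large multiples of the symbols at a sparser set of positions, which it passes to its parent.

An inner-product test shows that a false message with many errors among the received positions must also have many errors among the positions passed on. Away from the roots, additions and subtractions balance. The test values for the true message are then concentrated and contribute only one color. A root subtracts nothing, so a false message is caught there.

The difficulty is to fit all counters into a memory barely longer than the message. We overlap them so that later nodes disturb earlier ones only slightly. Earlier nodes do scramble the counters of later ones. However, we compare two messages only along the path to their *first* differing leaf, and along this path the scrambling is the same for both.

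### 3.1 Parameters

Put
$$\beta=2^h,\qquad B=\beta^{h^2},\qquad \eta=\beta^{-4h},\qquad Q=B\beta^{h}/\eta=2^{h^3+5h^2}.$$
A *digit* is an integer in $[0,\beta/4)$. A *symbol* is an integer $\sum_{\lambda=1}^{h^2}z_\lambda\beta^{h^2-\lambda}$ in which every $z_\lambda$ is a digit. We call $z_\lambda$ its $\lambda$-th digit. Symbols are smaller than $B$, and the set $\Sigma$ of symbols has $\log|\Sigma|=(1-2/h)h^3$.

Let $D$ be the largest power of two for which $W=(1+9/h)h^3D$ satisfies $(h^2+h)W\le\log(n/2)$. Put $S=\lfloor \log(n/2)/W\rfloor-h$, so that $h^2\le S\le 3h^2$.

The *memory* has $\lfloor\log(n/2)\rfloor$ bits, and $Y$ is the set of its possible contents. We mark off $S+h$ disjoint *slots* of $W$ bits each. The message set is $J=\Sigma^{SD}$. Since $SW\ge(1-1/h)\log(n/2)$,
$$\log|J|\ge(1-2/h)(1-9/h)(1-1/h)\log(n/2)\ge(1-13/h)\log n. \tag{1}$$

The next claim gives the shape of the trees (see Appendix A.2).

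**Claim 3.1.** *There are powers of two $G_0<G_1<\dots<G_L=D$, with $3\le L\le h$, $G_0\le h^{15}$ and $G_1\le h^{18}$, such that for all $0\le\ell<L$,*
$$G_{\ell+1}\ge h^3G_\ell\qquad\text{and}\qquad G_\ell\ge h^4\log G_{\ell+3}.$$
*Here and below, $G_\ell=D$ for $\ell>L$.*

We use $S$ ordered forests, called *stages*. Each has $G_\ell$ nodes at level $\ell$, with the roots at level $0$ and the leaves at level $L$. A node at level $\ell<L$ has $g_\ell=G_{\ell+1}/G_\ell$ children. A message assigns a symbol to each of the $SD$ leaves. Leaves are ordered by stage, and from left to right within a stage.

### 3.2 Encoding a message

Each node at level $\ell$ has $U_\ell$ *columns*. If $\ell\ge1$, each column has a *block* of $b_\ell$ symbols. The *word* of the node is the concatenation of its blocks. These objects are defined from the leaves upward.

- A leaf has one column, whose block is the symbol at that leaf. Thus $U_L=b_L=1$.
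- A node at level $\ell<L$ has a *table* with $g_\ell$ rows and $U_\ell=b_{\ell+1}U_{\ell+1}$ columns. Its rows are the words of its children, in order.
- For $1\le\ell<L$, split a column of the table into $h^2$ consecutive groups of equal size. Each group contains $g_\ell$ digits in total. The block of the column is the string of $b_\ell=(1+h^{-2})g_\ell$ symbols whose $\lambda$-th digits spell $\mathrm{Enc}$ of the $\lambda$-th group, for every $\lambda$.

The total length grows by a factor $1+h^{-2}$ per level, so
$$D\le G_{\ell+1}U_\ell\le(1+2/h)D\qquad(0\le\ell\le L). \tag{2}$$

Given messages $i\ne j$, let $v_0,\dots,v_L$ be the path from a root to the first leaf at which they differ. For $\ell<L$, call a column of $v_\ell$ *wrong* if its entry in the row of $v_{\ell+1}$ differs under $i$ and $j$. The single column of $v_L$ is also called wrong.

**Claim 3.2.** *For each $1\le\ell\le L$ there is an index $\lambda$ with the following properties.*

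1. *At every position, the words of $v_\ell$ under $i$ and $j$ agree in the first $\lambda-1$ digits.*
2. *In the block of each wrong column of $v_\ell$, the $\lambda$-th digits differ in at least $b_\ell/h^4$ positions.*

**Proof.** For the leaf, take the first differing digit. Otherwise, take the group that contains the row of $v_{\ell+1}$. Earlier groups come from children to the left of $v_{\ell+1}$, whose words agree under $i$ and $j$. In a wrong column the $\lambda$-th groups differ, so Claim 2.1 applies. ∎

### 3.3 A counter that stays uniform

Let $\sigma$ be a $g\times b$ array of symbols, and let $m,R$ be positive integers. A *state* is an array in $\{0,\dots,R-1\}^{g\times b}$. It is *interior* if all its entries lie in $[mB,\,R-1-mB]$.

A counter responds to three kinds of *events*. Each event has a weight and a *regular* outcome. Some outcomes *emit* the index of a column.

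| Event | Weight | Regular outcome | Irregular outcome |
|---|---|---|---|
| row $c$ | $m$ | add row $c$ of $\sigma$ to row $c$ of the state | do nothing |
| column $u$ | $1$ | subtract $m$ times column $u$ of $\sigma$ from column $u$ of the state, and emit $u$ | do nothing |
| spare | $b$ | do nothing | emit one column and keep the state |

The total weight is $w=gm+2b$.

**Lemma 3.3.** *There is a randomized rule for choosing outcomes that keeps the state in range and has the following properties.*

1. *At an interior state, every outcome is regular.*
2. *Suppose the state is uniform and the event is drawn independently, with probability proportional to its weight. Then the new state is uniform and independent of the emission, and each column is emitted with probability $1/w$.*

**Proof.** Consider the walk in $\mathbb Z^{g\times b}$ that adds each row of $\sigma$ exactly $m$ times, and then subtracts $m$ times each column, one column per step. This walk is closed, and each coordinate varies by at most $mB$ along it.

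We build a directed multigraph on the states. For every translate of the walk that stays in range, insert one arc per step, labeled by the corresponding event. An arc for column $u$ emits $u$.

A step of the walk and one specified endpoint of that step determine the translate. Hence, at each state, at most $m$ arcs labeled by a given row leave. Likewise, at most one arc labeled by a given column leaves, and at most one enters.

Now add loops at each state $z$:

- Add non-emitting loops until the number of outgoing arcs with each row or column label equals the weight of that label.
- For each column $u$ such that no arc emitting $u$ enters $z$, add a spare loop that emits $u$.
- Add non-emitting spare loops until there are $b$ spare loops.

The rule follows a uniformly random outgoing arc with the given label. At an interior state, every translate through the state is in range. The only added loops there are non-emitting spare loops, which proves (1).

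Every state has out-degree $w$. The multigraph is a union of closed walks, so every state also has in-degree $w$. Exactly one incoming arc emits each column. Under the hypothesis of (2) the traversed arc is uniform, and the conclusion follows. ∎

**Corollary 3.4.** *Start from a uniform state. Independently of it, let each event occur an independent Poisson number of times, with mean $\rho$ times its weight, and process the events in a uniformly random order.*

*Then the final state is uniform, and the numbers of emissions of the columns are independent $\mathrm{Poisson}(\rho)$ variables that are independent of the final state. For each event, the expected number of irregular occurrences is at most $2gbmB/R$ times the expected number of occurrences.*

**Proof.** Condition on the total number of occurrences. The events are then independent and drawn in proportion to their weights. By induction using Lemma 3.3, the emissions are independent and identically distributed, and the current state is uniform and independent of them. The first assertion follows by splitting the Poisson total.

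The state met by an event is uniform and independent of that event. It fails to be interior with probability at most $2gbmB/R$. ∎

### 3.4 The process

Let $\Gamma_\ell=QG_{\ell+2}$. In stage $s$, define
$$\rho_\ell=\Gamma_\ell^{\,8(S+1-s)}\big/\sqrt D\quad(1\le\ell\le L),\qquad F_\ell=\rho_{\ell+1}U_\ell\quad(0\le \ell<L),$$
$$m_\ell=\rho_{\ell+1}/\rho_\ell,\quad R_\ell=m_\ell\Gamma_\ell^2\quad(1\le\ell<L),\qquad R_0=\Gamma_1^{20S}.$$
Here $\rho_\ell$ is the sampling rate at level $\ell$, $R_\ell$ is the range of a counter, and $F_\ell$ is the expected number of symbols offered to one row. We suppress the dependence on $s$. The numbers $m_\ell$ and $R_\ell$ are powers of two.

From (2) we get
$$\rho_\ell U_\ell\ge\Gamma_\ell^7,\qquad \rho_\ell^2U_\ell\ge\Gamma_\ell^{15}\qquad(1\le\ell\le L). \tag{3}$$
Also $R_\ell\le\Gamma_{\ell+1}^{20S}$, so Claim 3.1 gives
$$\log R_\ell\le 60h^2(\log Q+\log G_{\ell+3})\le \frac{G_\ell\log Q}{h}\qquad(0\le\ell<L). \tag{4}$$
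In particular, $\log R_0\le 2h^{17}$. Since $D\ge(\log n)/h^{O(1)}$, it follows that $\rho_1\le R_0/\sqrt D\le1$.

**Memory layout.** Each level $\ell<L$ of stage $s$ has one *register*, shared by all $G_\ell$ nodes of that level. The register is a $g_\ell\times U_\ell$ array of cells. Each cell is an integer with $(G_\ell-1)\log Q+\log R_\ell$ bits. By (2) and (4), the register occupies at most
$$(1+1/h)\,G_{\ell+1}U_\ell\log Q\le(1+1/h)(1+2/h)(1+5/h)\,h^3D\le W$$
bits. We place it in slot $s+\ell$. Different levels of one stage therefore use different slots, while different stages reuse slots.

Let $v$ be the $p$-th node from the left at level $\ell$. Its *reading* of a cell with value $Z$ is
$$\frac{Z\bmod R_\ell Q^{G_\ell-p}}{Q^{G_\ell-p}}\in[0,R_\ell).$$
The integer part of the reading occupies $\log R_\ell$ consecutive bits of the cell. These bits are the *window* of $v$, and $v$ changes only its windows. If the node in position $p'\ge p$ changes the value of its window by $\Delta$, then the reading of $v$ changes by exactly
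$$Q^{p-p'}\Delta. \tag{5}$$

Finally, cut the table of $v$ into $U_{\ell+1}$ *tiles* of size $g_\ell\times b_{\ell+1}$. The $a$-th tile consists of the $a$-th blocks of the children of $v$. Its symbols form the array $\sigma$ of Section 3.3. Its state consists of the windows of $v$ in the corresponding cells.

> **The process defining $y(x,j)$.**
>
> **Randomness.** The variable $x$ has the following independent parts:
> - a uniformly random initial memory;
> - a *clock* $\tau_{v,u}\sim\mathrm{Poisson}(\rho_\ell)$ for every column $u$ of every node $v$ at a level $\ell\ge1$;
> - a $\mathrm{Poisson}(b_{\ell+1}\rho_\ell)$ number of spare events for every tile at a level $1\le\ell<L$;
> - a separate infinite supply of random bits for every tile.
>
> **Updates.** For $s=1,\dots,S$, run stage $s$ as follows.
> 1. Each leaf $v$ emits its column $\tau_{v,1}$ times.
> 2. For $\ell=L-1,\dots,1$, process the nodes $v$ of level $\ell$ from left to right. The $a$-th tile of $v$ receives one row-$c$ event for each emission of column $a$ by child $c$. It also receives $\tau_{v,u}$ events for each of its columns $u$, and its spare events. It processes all these in a random order using Lemma 3.3, with $m=m_\ell$ and $R=R_\ell$.
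> 3. Process the roots from left to right. Their tiles receive row events as above, and no other events. A row event is regular if the result stays in range, and does nothing otherwise.
>
> **Output.** The final memory is $y(x,j)$.

Let $X_v(x,j)$ denote the register of $v$ just before $v$ is processed.

**Claim 3.5.** *For fixed $x$, the register $X_v(x,j)$ depends only on the symbols at leaves that precede the subtree of $v$.*

**Proof.** The register has been changed only by earlier stages and by nodes to the left of $v$ at its level. The actions of a node are determined by $x$, its register, its table and the emissions of its children. Induction in the order of processing shows that these actions depend on no leaf beyond the subtree of that node. ∎

Now fix $j$ and consider the following invariant:

> The memory is uniform. The emission counts that have not yet been used are Poisson, with the rates $\rho_\ell$ of their levels. The memory and these counts are mutually independent.

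Step 1 preserves the invariant, and so does every tile in Step 2, by Corollary 3.4. Step 3 nearly preserves it (see Appendix A.3).

**Claim 3.6.** *If the invariant holds before a root is processed, then afterwards the joint distribution of its windows is within distance $1/Q$ of uniform.*

The new windows of a root depend only on its old windows and on the counts it used. They are therefore independent of the remaining memory and counts.

Define the *ideal run* by replacing these windows, after each root, with exactly uniform ones through an optimal coupling. The invariant holds throughout the ideal run. The two runs coincide except with probability $SG_0/Q=o(1)$. In particular,
$$y(x,j)\text{ is within distance }o(1)\text{ of uniform.} \tag{6}$$
Below we bound probabilities in the ideal run and pay this $o(1)$ once.

### 3.5 The change in a row

Fix a node $v$ at level $\ell<L$ and the row of one child $c$. For a position $u\in[U_\ell]$ in this row, we use the following notation.

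- $\sigma_u(j)$ is the symbol at position $u$ under message $j$.
- $\xi_u(\cdot)$ is the reading by $v$ of the corresponding cell, minus its mean under a uniform memory.
- $a(u)$ is the column of $c$ whose block contains position $u$.

Put
$$w_u=\tau_{c,a(u)}-m_\ell\,\tau_{v,u},$$
where the second term is omitted if $\ell=0$. Note that $w_u$ depends only on $x$. If every outcome were regular and nothing happened after $v$, the reading would change by $w_u\sigma_u(j)$. Define the error $e_u$ by
$$\xi_u\big(y(x,j)\big)-\xi_u\big(X_v(x,j)\big)=w_u\sigma_u(j)+e_u. \tag{7}$$

**Lemma 3.7.** *For every $j$, the following hold with probability $1-o(1)$. Every leaf $v$ has $\tau_{v,1}\ge\rho_L/2$, and every row at every level $\ell<L$ satisfies*
$$\sum_u|e_u|\le\eta F_\ell/\beta.$$

**Proof.** For a node at level $\ell\ge1$, the sum of its clocks and its total number of emissions are both Poisson with mean $\rho_\ell U_\ell\ge\Gamma_\ell^7$. By Chebyshev's inequality and a union bound, with probability $1-o(1)$ all these totals are within a factor two of their means. We call these the *count bounds*. They include the statement about leaves.

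The error has three sources. We bound the contribution of each by $\eta F_\ell/(3\beta)$.

*Irregular outcomes.* For $1\le\ell<L$, Corollary 3.4 bounds the expected number of irregular events of each kind by their expected number times
$$\frac{2g_\ell b_{\ell+1}m_\ell B}{R_\ell}\le \frac{4G_{\ell+2}B}{\Gamma_\ell^2}\le\frac1{\Gamma_\ell}.$$
The factor $1/\Gamma_0$ is also valid at a root. There, one row of a tile receives $P\sim\mathrm{Poisson}(\rho_1)$ events. The $a$-th event is irregular only if some entry of that row started at $R_0-aB$ or above. So the expected number of irregular events in it is at most
$$\mathbb E[P^2]\,b_1B/R_0\le2\rho_1b_1B/R_0\le\rho_1/\Gamma_0.$$

An irregular row-$c$ event of $v$ contributes at most $b_{\ell+1}B$ to $\sum_u|e_u|$. So does an irregular column or spare event of $c$. An irregular column event of $v$ contributes at most $m_\ell B$.

The expected total contribution is thus at most $4BF_\ell/\Gamma_\ell$. By Markov's inequality, it exceeds $\eta F_\ell/(3\beta)$ with probability at most $12\beta^{1-h}/G_{\ell+2}$. Each level of each stage has $G_{\ell+1}$ rows. The probability of any failure is therefore at most $12SL\beta^{1-h}=o(1)$.

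*Later nodes of the same level and stage.* Under the count bounds, each node changes its windows in a given row by at most $4BF_\ell$ in total absolute value. By (5), the later nodes contribute at most
$$4BF_\ell\sum_{a\ge1}Q^{-a}\le 8BF_\ell/Q\le\eta F_\ell/(3\beta).$$

*Later stages.* Suppose $v$ is in stage $s$. Its slot is later used only by level $\ell-a$ of stage $s+a$, for $1\le a\le\ell$. In particular, there is nothing to prove when $\ell=0$.

Row events at such a level arrive at rate
$$\Gamma_{\ell-a+1}^{8(S+1-s-a)}\big/\sqrt D\le\rho_\ell/\Gamma_\ell^8,$$
where $\rho_\ell$ refers to stage $s$. By (2) and the count bounds, that level performs at most $8D\rho_\ell/\Gamma_\ell^8$ updates of single windows. By (4), each update changes at most $\Gamma_\ell/h$ bits. Summing over $a$, at most $8D\rho_\ell/\Gamma_\ell^7$ bits of the slot change.

Each of these bits lies in at most one cell of the register of $v$. The reading of an affected cell changes by less than $R_\ell=m_\ell\Gamma_\ell^2$. The contribution is therefore at most
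$$8D\rho_{\ell+1}/\Gamma_\ell^5\le 8G_{\ell+1}F_\ell/\Gamma_\ell^5\le\eta F_\ell/(3\beta).$$
This completes the proof. ∎

### 3.6 The colors

Keep the row fixed, and fix a digit index $\lambda$. Put $\pi=\beta^{h^2-\lambda}$. For a message $i$, write
$$\sigma_u(i)=H_u(i)+\pi\big(\phi_u(i)+\zeta_u(i)\big).$$
Here $H_u(i)$ is the contribution of the first $\lambda-1$ digits, and $\phi_u(i)$ is the $\lambda$-th digit. The remainder satisfies $0\le\zeta_u(i)\le1/4$, because digits are smaller than $\beta/4$. Let
$$\psi_u(i)=\phi_u(i)H_u(i)+\pi\,\phi_u(i)^2/2\ \in[0,\beta B].$$
The two *test values* for this row and digit index are
$$f(x,i)=\sum_u\phi_u(i)\,\xi_u\big(X_v(x,i)\big)+\sum_u w_u\psi_u(i),\qquad f'(y,i)=\sum_u\phi_u(i)\,\xi_u(y).$$

The color $\chi(x,i)$ lists the numbers $f(x,i)/(\eta F_\ell)$, rounded to the nearest integer, over all stages, rows and digit indices. The color $\chi'(y,i)$ is defined from $f'$ in the same way.

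**Lemma 3.8.** *For every $j$, the following holds with probability $1-o(1)$. All entries of $\chi(x,j)$ and $\chi'(y(x,j),j)$ at levels $\ell\ge1$ are zero, and all entries at level $0$ have absolute value at most $R_0^2$.*

**Proof.** In the ideal run, both $X_v$ and the final memory are uniform. For either of them, $\sum_u\phi_u(j)\xi_u$ has mean zero and variance at most $\beta^2R_\ell^2U_\ell$.

Let $\ell\ge1$. We use $F_\ell=m_\ell\rho_\ell U_\ell$ and $4\beta B/\eta\le\Gamma_\ell$. By Chebyshev's inequality and (3), such a sum reaches $\eta F_\ell/4$ in absolute value with probability at most
$$\frac{(4\beta/\eta)^2\,\Gamma_\ell^4}{\rho_\ell^2U_\ell}\le\Gamma_\ell^{-9}.$$

Next, $\mathbb E[w_u]=0$. The clocks are independent, so the variance of $\sum_uw_u\psi_u(j)$ is at most
$$\beta^2B^2\big(b_{\ell+1}^2\rho_{\ell+1}U_{\ell+1}+m_\ell^2\rho_\ell U_\ell\big)=\beta^2B^2(b_{\ell+1}+m_\ell)F_\ell.$$
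This sum reaches $\eta F_\ell/4$ in absolute value with probability at most
$$\frac{2b_{\ell+1}\Gamma_\ell^2}{\rho_\ell U_\ell}\le\Gamma_\ell^{-4}.$$
One level of one stage has $h^2G_{\ell+1}\le\Gamma_\ell$ choices of a row and a digit index. A union bound proves the first assertion.

At level $0$ we have $\rho_1^2U_0\ge\rho_1^2U_1\ge1$, and so $\sqrt{U_0}\le F_0$. Each test value has expected absolute value at most
$$\beta R_0\sqrt{U_0}+\beta BF_0\le2\beta R_0F_0.$$
It exceeds $R_0^2\,\eta F_0$ with probability at most $2\beta/(\eta R_0)\le1/Q$. There are at most $2Sh^2G_1\le6h^{22}$ such values, and another union bound completes the proof. ∎

Call $(x,j)$ *good* if the conclusions of Lemmas 3.7 and 3.8 hold. It remains to show that the colors identify the message.

**Lemma 3.9.** *Let $(x,j)$ be good and let $y=y(x,j)$. If $\chi(x,i)=\chi(x,j)$ and $\chi'(y,i)=\chi'(y,j)$, then $i=j$.*

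**Proof.** Suppose $i\ne j$, and let $v_0,\dots,v_L$ be the path to their first differing leaf. For $\ell\ge1$, put
$$T_\ell=\sum_{u\text{ wrong}}\tau_{v_\ell,u},\qquad\theta_\ell=\beta^{-3(L-\ell)-1}.$$
We prove by downward induction that
$$T_\ell\ge\theta_\ell\,\rho_\ell U_\ell, \tag{8}$$
and then reach a contradiction at level $0$. Lemma 3.7 gives (8) for $\ell=L$.

Assume (8) at level $\ell+1$. Consider the row of $c=v_{\ell+1}$ in the table of $v=v_\ell$, with the index $\lambda$ that Claim 3.2 gives for $c$. Then $H_u(i)=H_u(j)$ for all $u$. By Claim 3.5, $X_v(x,i)=X_v(x,j)$.

Put $d_u=\phi_u(j)-\phi_u(i)$. Equation (7) gives
$$\big[f'(y,j)-f(x,j)\big]-\big[f'(y,i)-f(x,i)\big]=\sum_uw_u\kappa_u+\sum_ud_ue_u,$$
where
$$\kappa_u=d_u\sigma_u(j)-\psi_u(j)+\psi_u(i)=\pi\big(d_u^2/2+d_u\zeta_u(j)\big).$$
The colors agree, so the left side of the first identity has absolute value at most $2\eta F_\ell$. Since $|d_u|\le\beta$, Lemma 3.7 yields
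$$\sum_uw_u\kappa_u\le3\eta F_\ell. \tag{9}$$

If $d_u=0$, then $\kappa_u=0$. Otherwise column $u$ of $v$ is wrong, and $\pi/4\le\kappa_u\le\pi\beta^2$, because $d_u$ is a nonzero integer and $0\le\zeta_u(j)\le1/4$. By Claim 3.2 and the induction hypothesis,
$$\sum_u\tau_{c,a(u)}\,\kappa_u\ge\frac\pi4\cdot\frac{b_{\ell+1}}{h^4}\cdot T_{\ell+1}\ge\frac{\pi\,\theta_{\ell+1}F_\ell}{4h^4}. \tag{10}$$

We have $\pi\ge1$, $\theta_{\ell+1}\ge\beta^{-3h-1}$ and $\eta=\beta^{-4h}$. So the right side of (9) is at most half the right side of (10).

If $\ell=0$, the left sides of (9) and (10) are equal, which is a contradiction. If $\ell\ge1$, subtracting (9) from (10) gives
$$m_\ell\,\pi\beta^2\,T_\ell\ \ge\ m_\ell\sum_u\tau_{v,u}\kappa_u\ \ge\ \frac{\pi\,\theta_{\ell+1}F_\ell}{8h^4}.$$
Since $F_\ell=m_\ell\rho_\ell U_\ell$ and $8h^4\le\beta$, this proves (8) at level $\ell$. ∎

**Proof (Theorem 4).** Condition 1 of Definition 3 follows from (6) and Lemmas 3.7 and 3.8. Condition 3 is Lemma 3.9. The number of color pairs of good pairs is at most
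$$(2R_0^2+1)^{6h^{22}}\le2^{h^{40}},$$
because $\log R_0\le2h^{17}$. The bound on $|J|$ is (1). ∎

**Proof (Theorem 1).** Apply Lemma 2.2 to the test of Theorem 4, and add isolated vertices to reach $n$. With $K=2^{h^{40}}$, we obtain $r\ge n/(32K)$ and $t\ge n^{1-13/h}/(8K^2)$. Since $100\log^* n\le h<200\log^* n$, both stated bounds hold for large $n$. ∎

## 4 An $n^{2-o(1)}$ lower bound for $(1-\epsilon)$-approximation

The hard distributions in this section are those of [GKK12] and [AKLY15], applied to the new graphs. Both reduce to one game.

> **The recovery game** for an $(r,t)$-RS graph with matchings $M_1,\dots,M_t$ and a constant $\gamma>0$.
> - Alice receives a subgraph that keeps each edge independently with probability $1/2$.
> - Bob receives an independent uniform index $p\in[t]$.
> - After one message from Alice, Bob lists edges of $M_p$. He wins if he lists at least $\gamma r$ edges and Alice holds all of them.

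**Lemma 4.1.** *Winning with probability at least $\gamma$ requires a message of at least $\gamma^2rt/2-t-\log(2/\gamma)$ bits.*

**Proof.** By averaging, we may assume that the protocol is deterministic. Let its messages have $s$ bits. With probability at least $\gamma/2$ over Alice's graph, Bob wins on at least $\gamma t/2$ indices.

Fix a message and a set of at least $\gamma t/2$ indices. These determine Bob's lists. To win on all these indices, he needs at least $\gamma^2rt/2$ specified edges to be present. A union bound over messages and index sets gives $2^{s+t-\gamma^2rt/2}\ge\gamma/2$. ∎

**Proof (Theorem 2).** Take the graph of Theorem 1 on $n_0=\lfloor n/2\rfloor$ vertices. Alice streams her subgraph. Bob then attaches a new pendant vertex to each of the $n_0-2r$ vertices not covered by $M_p$. The resulting graph is bipartite and has at most $n$ vertices.

Let $Z$ be the number of edges of $M_p$ that Alice holds. Then $\mathsf{opt}\ge n_0-2r+Z$, and $Z\ge r/3$ with probability $1-o(1)$.

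Since $M_p$ is induced, every edge outside it meets one of the $n_0-2r$ uncovered vertices. So any matching has at most $n_0-2r$ edges outside $M_p$. We have $\epsilon n\le r/12$. Thus, when $Z\ge r/3$, a $(1-\epsilon)$-approximate matching contains at least $r/4$ edges of $M_p$.

Bob therefore wins the game for $\gamma=1/4$ with probability $2/3-o(1)$. By Lemma 4.1 the algorithm uses $\Omega(rt)$ bits, which exceeds $n^{2-1/\log^* n}$ for large $n$.

For the last assertion, let $a=\lfloor(\log(1/\epsilon))^{1/42}\rfloor$, and let $n$ be the tower of twos of height $a$. For small $\epsilon$, the first assertion gives $f(\epsilon)\ge n^{\delta-1/a}\ge\log n$. This is the tower of height $a-1$. ∎

**Proof (Theorem 3).** Take the graph of Theorem 1 on $n_0=\lfloor n/(25\alpha)\rfloor$ vertices, and let $k=\lceil12\alpha n_0/r\rceil$. Then $k\le2^{(\log^* n)^{42}}$ for large $n$.

Give each player a copy of the graph in which every edge is kept independently with probability $1/2$. In each copy, choose one of the $t$ matchings uniformly and call it *special*. The vertices covered by the special matching are private to that copy. Identify the other vertices across all copies, respecting the two sides. There are $n_0-2r+2kr\le n$ vertices in total. Name them by a uniformly random injection into $[n]$.

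With probability $1-o(1)$, the special matchings show that $\mathsf{opt}\ge kr/3$. At most $n_0\le kr/(12\alpha)$ edges of any matching meet shared vertices. So with probability at least $1/2$, the output is valid and contains at least $kr/(4\alpha)$ special edges. In that case, at least $k/(8\alpha)$ players contribute at least $r/(8\alpha)$ special edges each. Some fixed player is among them with probability at least $\gamma=1/(16\alpha)$.

The names in this player's copy are independent of its edges and of its special index. Alice can therefore act as this player, using public randomness for the names. Bob knows the special index, samples the rest of the instance, and simulates the other players and the coordinator. Lemma 4.1 shows that the fixed player sends $\Omega(rt)$ bits, which exceeds $n^{2-1/\log^* n}$ for large $n$. ∎

## 5 Conclusions

We constructed graphs with $n^{2-o(1)}$ edges that decompose into induced matchings of size $n/2^{(\log^* n)^{O(1)}}$. As a result, the single-pass space complexity of $(1-\epsilon)$-approximate matching is $n^{2-o(1)}$ already for an $\epsilon$ that tends to zero more slowly than the reciprocal of every iterated logarithm. Any bound of the form $f(\epsilon)n^{2-\delta}$ must have a tower-type $f$. This holds both for the space of an algorithm and for the number of edges in an RS graph with matchings of size $\epsilon n$.

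It remains open whether polynomially many induced matchings of linear size exist. In our construction the fraction of errors guaranteed by (8) falls at each level, and there are about $\log^* n$ levels. Reaching linear size by this method would require a way to combine the children's tests without this repeated loss.

## A Omitted Proofs

### A.1 Proof of Claim 2.1

A Hamming ball of radius $b/h^4$ in $\{0,\dots,q-1\}^b$ has at most
$$(eh^4q)^{b/h^4}\le q^{4g/h^4}\le q^{g/h^2}=q^{b-g}$$
points. Choose codewords greedily, removing this ball around each chosen word. At least $q^g$ words are chosen. ∎

### A.2 Proof of Claim 3.1

Let $A_0=D$, which exceeds $h^{15}$ for large $n$. Let $A_{a+1}$ be the least power of two that is at least $2h^4\log A_a$. Stop at the first index $p$ with $A_p\le h^{15}$.

For $a<p$ we have $A_a>h^{15}$ and $A_{a+1}\le4h^4\log A_a$. Therefore
$$A_{a+1}\le A_a/h^9\qquad\text{and}\qquad A_{a+1}/h^5\le\log(A_a/h^5).$$
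The second inequality shows that $p\le\log^* n$. Take $G_0,\dots,G_L$ to be the sequence
$$A_p,\ h^3A_p,\ h^6A_p,\quad A_{p-1},\ h^3A_{p-1},\ h^6A_{p-1},\quad\dots,\quad A_1,\ h^3A_1,\ h^6A_1,\quad A_0.$$
Then $3\le L=3p\le h$, $G_0\le h^{15}$ and $G_1\le h^{18}$. Consecutive ratios are at least $h^3$ by the first inequality.

If $G_\ell$ lies in the triple that starts with $A_{a+1}$, then $G_{\ell+3}\le h^6A_a\le A_a^2$. Hence
$$h^4\log G_{\ell+3}\le2h^4\log A_a\le A_{a+1}\le G_\ell,$$
as required. ∎

### A.3 Proof of Claim 3.6

Write $b=b_1$, $\rho=\rho_1$ and $R=R_0$. The rows of the tiles of a root evolve independently. Consider one of them. It starts uniform on $\{0,\dots,R-1\}^b$ and receives $P\sim\mathrm{Poisson}(\rho)$ events. Each event adds the same vector if the result stays in range.

Given $P$, let $\mu_P$ be the density of the final state with respect to the uniform distribution. Then $\mu_0=1$. For $P\ge1$, each state has at most $P+1$ preimages, so $|\mu_P-1|\le P$. A state with all entries in $[PB,\,R-1-PB]$ has exactly one preimage. The other states have total measure at most $2bPB/R$. Thus, in $L^2$ of the uniform measure,
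$$\|\mu_P-1\|_2\le P^2\sqrt{2bB/R}.$$

Since $\rho\le1$, we have $\mathbb E[P^2]\le2\rho$. By the triangle inequality, the unconditional density $\mu=\mathbb E[\mu_P]$ satisfies $\|\mu-1\|_2^2\le8\rho^2bB/R$.

The root has $g_0U_1$ tile rows, and $b\,g_0U_1=g_0U_0\le2D$ by (2). The sum of $\|\mu-1\|_2^2$ over these rows is at most
$$\frac{16B\rho^2D}{R}\le \frac{16B\,\Gamma_1^{16S}}{\Gamma_1^{20S}}\le Q^{-2}.$$
The quantity $1+\|\mu-1\|_2^2=\|\mu\|_2^2$ is multiplicative over independent rows. So the joint density is at squared $L^2$ distance at most $e^{Q^{-2}}-1\le2Q^{-2}$ from $1$. By the Cauchy–Schwarz inequality, the total variation distance from uniform is at most $1/Q$. ∎
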